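\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fk}{\mathfrak k}
\newcommand{\dbl}{[\hskip -1.5pt[}
\newcommand{\dbr}{]\hskip -1.5pt]}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Span}{\operatorname{span}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Exa}[Thm]{Example}

\begin{document}

\title{Approximation and independence of formal mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}
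\subjclass[2020]{13B40, 32B05, 32H02, 35A27, 39B32}
\keywords{Formal map, Artin approximation with constraints, characteristic variety, functional equation, CR-mapping}

\begin{abstract}
We prove that Artin's approximation theorem holds for analytic equations $\Phi(x,f_1\circ\pi_1,\dots,f_k\circ\pi_k)=0$ involving any number of flat holomorphic maps $\pi_i$, provided that the vector fields tangent to the fibers of any two of them generate the tangent bundle, by brackets, off a set of codimension two. This is deduced from an independence theorem for arbitrary analytic systems of partial differential equations: if two such systems have no common characteristics, every convergent relation between their formal solutions follows from the relations that each solution satisfies alone. We give an application to formal CR-mappings and determine all constraints given by subsets of coordinates for which approximation holds.
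\end{abstract}

\maketitle

\section{Introduction and results}

By the theorem of {\sc Artin} \cite{A68}, the convergent solutions of a system of analytic equations are dense among the formal ones. In many geometric problems, however, each unknown is allowed to depend only on certain functions of the variables, and the system takes the form
\begin{equation}\label{eq}
\Phi\big(x,f_1(\pi_1(x)),\dots,f_k(\pi_k(x))\big)=0 .
\end{equation}
Here $\Phi$ and the maps $\pi_i\colon(\C^n,0)\to(\C^{n_i},0)$, $n_i\ge1$, are given and holomorphic, and the $f_i$ are unknown formal maps. We say that $(\pi_1,\dots,\pi_k)$ has the \emph{approximation property} if every formal solution of every such system agrees, to any prescribed order, with a convergent solution.

The question goes back to {\sc Artin} (see \cite{PR19,R18}), and the examples of {\sc Gabrielov} \cite{Ga71} and {\sc Becker} \cite{B77} show that the property can fail even for coordinate projections. CR-geometry leads to the case $k=2$, with $\pi_1,\pi_2$ the two projections of the complexification of a real submanifold. {\sc Meylan--Mir--Zaitsev} \cite{MMZ03} proved approximation there for algebraic equations, under a finite type condition on the pair of projections. Our first result shows that a condition of this kind suffices for all analytic equations and for any number of maps.

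Let $\fX(\pi)$ denote the set of germs of holomorphic vector fields annihilating a map $\pi$. We call a pair $(\pi,\pi')$ \emph{of finite type in codimension one} if the Lie algebra generated by $\fX(\pi)$ and $\fX(\pi')$ spans $T\C^n$ off an analytic germ of codimension at least two. Recall that $\pi_i$ is \emph{flat} if $\pi_i^{-1}(0)$ has codimension $n_i$. Submersions and nonconstant functions are flat. For a formal map $f(y)$, let $I(f)$ be the ideal of all convergent series $h(y,v)$ with $h(y,f(y))=0$.

\begin{Thm}\label{approx}
Let $\pi_1,\dots,\pi_k$ be flat holomorphic map germs on $(\C^n,0)$ such that $(\pi_i,\pi_j)$ is of finite type in codimension one whenever $i\neq j$. Then $(\pi_1,\dots,\pi_k)$ has the approximation property. More precisely, if $(f_1,\dots,f_k)$ is a formal solution of \eqref{eq}, then so is every $(g_1,\dots,g_k)$ with $I(g_i)\supset I(f_i)$ for all $i$.
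\end{Thm}

Nothing is assumed about the rank or the singularities of $\Phi$, or about the solution. The second assertion allows equal unknowns to be given equal approximations. Hence the theorem also covers functional equations with one unknown evaluated at several arguments, such as addition theorems or the Yang--Baxter equation with additive spectral parameter. Neither flatness nor the condition on the codimension can be omitted (Examples~\ref{pade} and~\ref{euler}).

Theorem~\ref{approx} comes from a more general fact, in which being constant along the fibers of a map is replaced by an arbitrary nonlinear system of partial differential equations. The equations satisfied by a formal map, linearized along that map, have a characteristic variety. We say that two formal maps have \emph{no common characteristics} if these varieties share neither a nontrivial involutive subvariety projecting onto the base nor the conormal of a hypersurface (Definition~\ref{nochar}). This holds in particular if they meet only along the zero section.

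\begin{Thm}\label{indep}
Let $f$ and $g$ be formal maps on $(\C^n,0)$ with no common characteristics, and let $\Phi(x,v,w)$ be a convergent power series with $\Phi(x,f(x),g(x))=0$. Then
\[
\Phi(x,v,g(x))\in I(f)\,\C\dbl x,v\dbr .
\]
\end{Thm}

The hypothesis passes from $f$ and $g$ to their jets, so relations involving derivatives are covered as well. For scalar series we obtain:

\begin{Cor}\label{scalar}
Two divergent power series with no common characteristics satisfy no nontrivial convergent relation. If the $\pi_i$ are as in Theorem~{\rm\ref{approx}} and $f_1,\dots,f_k$ are divergent scalar series, then \eqref{eq} forces $\Phi=0$. This applies in particular when $\pi_1,\dots,\pi_k$ are pairwise coprime nonconstant functions vanishing at $0$.
\end{Cor}

For instance, no convergent relation links a divergent solution of the heat or the Korteweg--de Vries equation with a divergent solution of $g_{tt}-g_{xx}=\sin g$.

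For a real-analytic submanifold $M\subset\C^N$, let $\mathcal M\subset\C^N_Z\times\C^N_\zeta$ denote its complexification.

\begin{Cor}\label{CR}
Let $M\subset\C^{N_1}\times\dots\times\C^{N_k}$ be a real-analytic submanifold through $0$ such that the $2k$ projections $Z_j,\zeta_j\colon\mathcal M\to\C^{N_j}$ are flat and pairwise of finite type in codimension one. Then every formal map $(f_1(Z_1),\dots,f_k(Z_k))$ sending $M$ into a real-analytic set $M'$ agrees, to any prescribed order, with a holomorphic map of the same form sending $M$ into $M'$.
\end{Cor}

For $k=1$ the hypothesis holds if $M$ is generic and minimal, and one obtains the approximation statement of \cite{MMZ03} without algebraicity of the target (see \cite{M14} for this circle of questions). For $k\ge2$ the manifold may even be Levi-flat, as is $\{\operatorname{Im}(Z_1+Z_2)=0\}\subset\C\times\C$.

When the $\pi_i$ are coordinate projections, as in the original form of {\sc Artin}'s question, a separate and more elementary argument gives a complete answer.

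\begin{Thm}\label{coord}
Let $J_1,\dots,J_k$ be distinct nonempty subsets of $\{1,\dots,n\}$. The projections $x\mapsto(x_j)_{j\in J_i}$ have the approximation property if and only if each $J_i$ has at most one element in common with the union of the other sets.
\end{Thm}

We do not know whether a single shared function can likewise be allowed in the general setting of Theorem~\ref{approx}.

Earlier positive results for analytic equations with constraints include the theorem of {\sc Milman} \cite{Mi78} on holomorphic solutions of real-analytic equations and the nested theorem of {\sc Denef--Lipshitz} \cite{DL80} for unknowns of one variable. Approximation of formal CR-mappings was obtained for nondegenerate maps in \cite{BMR02}, for algebraic targets in \cite{MMZ03} and for partially algebraic ones in \cite{M16}. The convergence problem for minimal sources and analytic targets was settled by {\sc Lamel--Mir} \cite{LM18}. The closest precursor of Theorem~\ref{indep} is \cite[Proposition~4.3]{MMZ03}, which concerns polynomial relations between a formal map and its conjugate. Independence statements for special classes of divergent series were proved by summability methods in \cite{RSS07,CMS20}.

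The CR results just mentioned propagate convergence along Segre sets, solving analytic equations at each step. With three maps one is left with differential equations along the fibers, as the example $f_1(x)f_2(y)=f_3(x+y)$ shows, and these may be singular. In the setting of Theorem~\ref{indep} there are no fibers at all. We therefore proceed differently. The relations between $f$ and the jets of $g$ define a formal variety containing the graph of $f$, an analog of the reflection ideal of \cite{BMR02}. Its variation with $g$ is a module over the ring of differential operators. Using the involutivity theorem of {\sc Gabber} \cite{Gb81}, we show that this module is a unipotent connection of finite rank. The variety then has a convergent piece near a generic arc of the graph, and the rank theorem of {\sc Gabrielov} \cite{Ga73} makes it convergent. The use of differentials to prove independence follows {\sc Ax} \cite{Ax71}. Derivations compatible with holomorphic functions appear in \cite{W08}, and modules of jets of differential varieties in \cite{PZ03}.

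Sections \ref{diff} and \ref{leaves} contain the algebraic and the analytic part of this argument. They are combined in \S\ref{main}, where Theorem~\ref{indep} is proved. The remaining statements are proved in \S\S\ref{proofs}--\ref{last}.

\section{Notation and definitions}

\subsection{Formal maps}
We write $\hO:=\C\dbl x\dbr$, $x=(x_1,\dots,x_n)$, denote its quotient field by $K$, and set $\partial_l:=\partial/\partial x_l$. Convergent series into which a formal map $f$ is substituted are centered at $f(0)$. After a translation we may assume $f(0)=0$, and we do so except in explicit examples. The collection of all derivatives of $f$, including $f$ itself, is denoted by $jf$.

We use the following theorem from \cite{Ga73}; a complete proof is given in \cite{BCR21}.

\begin{Thm}[{\sc Gabrielov}]\label{rank}
Let $\varphi\colon(\C^a,0)\to(\C^b_y,0)$ be holomorphic of generic rank $\rho$, and let $\fq_0\subset\C\{y\}$ and $\fq\subset\C\dbl y\dbr$ be the ideals of those $P$ with $P\circ\varphi=0$. Then $\dim\C\dbl y\dbr/\fq\ge\rho$. If equality holds, then also $\dim\C\{y\}/\fq_0=\rho$.
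\end{Thm}

In the case of equality we have $\fq=\fq_0\C\dbl y\dbr$, because the completion of an analytic local domain is a domain of the same dimension.

\subsection{Characteristics}
Let $D$ be the Noetherian ring of differential operators with coefficients in $\hO$, filtered by order. Its graded ring is $\hO[\xi]$, $\xi=(\xi_1,\dots,\xi_n)$, with the usual Poisson bracket. An ideal is \emph{involutive} if it is closed under this bracket. For a finitely generated $D$-module $\cE$, let $J(\cE)\subset\hO[\xi]$ be the radical of the annihilator of $\operatorname{gr}\cE$ for a good filtration. This homogeneous ideal does not depend on the filtration, and it can only increase when $\cE$ is replaced by a subquotient.

By \cite[Theorem~I]{Gb81}, $J(\cE)$ is involutive. So is each of its minimal primes $\fP$. Indeed, if $a,b\in\fP$ and $c\notin\fP$ lies in all the other minimal primes, then $\{ca,cb\}\in J(\cE)$, whence $c^2\{a,b\}\in\fP$.

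Let $f=(f_1,\dots,f_m)$ be a formal map. A \emph{differential equation of $f$} is an element $h\in\C\{x,v\}[v^\alpha:\alpha\in\N^n\setminus\{0\}]$ with $h(x,jf)=0$. Putting $v^0:=v$, its linearization is
\[
\Big(\sum_\alpha \frac{\partial h}{\partial v_i^\alpha}(x,jf)\,\partial^\alpha\Big)_{1\le i\le m}\in D^m .
\]
Let $\cL(f)$ be the quotient of $D^m$ by the submodule generated by all these linearizations, and put $J(f):=J(\cL(f))$. An irreducible $\varrho\in\hO$ is \emph{characteristic for $f$} if $P(x,d\varrho(x))\in(\varrho)$ for all homogeneous $P\in J(f)$.

\begin{Def}\label{nochar}
Formal maps $f$ and $g$ have \emph{no common characteristics} if
\begin{enumerate}
\item[(i)] every involutive homogeneous prime $\fP\supset J(f)+J(g)$ with $\fP\cap\hO=0$ contains $\xi_1,\dots,\xi_n$;
\item[(ii)] no irreducible $\varrho\in\hO$ is characteristic for both $f$ and $g$.
\end{enumerate}
\end{Def}

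Adding equations enlarges the ideal $J$, so it is enough to verify these conditions for some pair of systems solved by $f$ and by $g$.

\section{Differentials of a pair of formal maps}\label{diff}

Throughout \S\S\ref{diff}--\ref{main} we fix $f$ and $g$ with no common characteristics, and $m$ is the number of components of $f$. The goal of this section is Proposition~\ref{hull}.

\subsection{Analytic differentials}\label{omega}
Consider the ring
\[
B:=\C\{x,v,w\}[v^\alpha,w^\alpha:\alpha\neq0].
\]
Substitution of $jf$ and $jg$ maps $B$ to $\hO$. Let $L\subset K$ be the quotient field of the image. More generally, let $B'\subset B$ be obtained by keeping only some of the variables $v^\alpha,w^\alpha$ with $\alpha\ne0$. Let $\fk'\subset B'$ be the kernel of the substitution and $L'\subset L$ the quotient field of $B'/\fk'$.

A $\C$-derivation $L'\to L$ is \emph{analytic} if it obeys the chain rule on all $h(x,f,g)$ with $h\in\C\{x,v,w\}$. Let $\Omega(L')$ be the $L'$-vector space spanned by the differentials of the variables of $B'$, subject to the relations $dh=0$ for $h\in\fk'$. Analytic derivations $L'\to L$ are the same as linear maps $\Omega(L')\to L$. In characteristic zero every derivation $L'\to L$ extends to $L$, and an extension of an analytic derivation is analytic. Hence $L\otimes\Omega(L')$ embeds into $\Omega:=\Omega(L)$. The exterior derivative $d\colon\Omega\to\Lambda^2\Omega$ is defined as usual, the relations being exact forms.

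The $\partial_l$ are analytic derivations of $L$. For $a\in L$ put
\[
\delta a:=da-\sum_l(\partial_la)\,dx_l .
\]
These forms span the annihilator $W\subset\Omega$ of $\partial_1,\dots,\partial_n$, and $\Omega=\Span(dx)\oplus W$. Since $d\delta a=\sum_l dx_l\wedge\delta(\partial_la)$, contraction with $\partial_l$ defines commuting operators $\partial_l\omega:=\iota_{\partial_l}d\omega$ on $W$, with
\[
\partial_l(a\,\delta b)=(\partial_la)\,\delta b+a\,\delta(\partial_lb).
\]
A vector space over $L$ or $K$ with such an action of the $\partial_l$ will simply be called a \emph{module}. We have $W=W_f+W_g$, where $W_f$ and $W_g$ are the submodules generated by the components of $\delta f$ and $\delta g$. Applying $\delta$ to the differential equations of $f$, we see that the $D$-submodule $D\,\delta f\subset K\otimes W$ is a quotient of $\cL(f)$. It spans $K\otimes W_f$. The same holds for $g$.

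\subsection{Modules of finite dimension}
Let $E$ be a module of finite dimension over $K$. We call $E$ \emph{smooth} at a prime $\fp\subset\hO$ of height one if it is spanned by a finitely generated $\hO_\fp$-submodule stable under the $\partial_l$. As $\hO_\fp$ is a discrete valuation ring, this property passes to submodules, quotients, duals and tensor products.

We call $E$ \emph{trivial} if it has a basis annihilated by the $\partial_l$, and \emph{unipotent} if it is a successive extension of trivial modules. A submodule of a unipotent module is unipotent. For a module over $L$, these terms refer to its tensor product with $K$.

\begin{Lem}\label{smooth}
If $\varrho$ is not characteristic for $f$, then every finite-dimensional subquotient $E$ of $K\otimes W_f$ is smooth at $\fp=(\varrho)$. The same holds for $g$.
\end{Lem}

\begin{proof}
Write $E=E'/E''$, and let $\cE$ be the image of $E'\cap D\,\delta f$ in $E$. This is a finitely generated $D$-module spanning $E$, and $J(\cE)\supset J(f)$. Let $\fP$ be a minimal prime of $J(\cE)$.

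Suppose that $\fP\cap\hO=\fp$. Being involutive, $\fP$ is stable under the bracket with $\varrho$, that is, under $\sum_l(\partial_l\varrho)\,\partial/\partial\xi_l$. Applying this operator $\nu$ times to a homogeneous $P\in J(f)$ of degree $\nu$ gives $\nu!\,P(x,d\varrho)\in\fP\cap\hO=\fp$. Thus $\varrho$ is characteristic, a contradiction.

If $\fP\cap\hO=0$, then $\fP$ contains all $\xi_l$, since $K\otimes\operatorname{gr}\cE$ has finite dimension. It follows that the $\xi_l$ are nilpotent on $(\operatorname{gr}\cE)_\fp$. Hence $\cE_\fp$ is finitely generated over $\hO_\fp$.
\end{proof}

\begin{Lem}\label{purity}
A finite-dimensional module $E$ that is smooth at every prime of height one is trivial.
\end{Lem}

\begin{proof}
Let $\cE_0$ be the $\hO$-span of a basis. For all but finitely many $\fp$, the lattice $\Lambda_\fp:=(\cE_0)_\fp$ is stable under the $\partial_l$. Choose stable lattices $\Lambda_\fp$ at the remaining primes. Since $\hO$ is factorial, $\cE:=\bigcap_\fp\Lambda_\fp$ lies between $b\cE_0$ and $b^{-1}\cE_0$ for some $b\neq0$. So $\cE$ is finitely generated over $\hO$, stable, and spans $E$.

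The series $\sum_\alpha(-x)^\alpha\partial^\alpha/\alpha!$ defines an operator on $\cE$ that is the identity modulo $(x)\cE$ and whose image is annihilated by the $\partial_l$. By Nakayama's lemma this image generates $\cE$.
\end{proof}

\subsection{The common part of the two linearizations}
The exterior derivative, taken modulo the $dx_l$, maps $W_g$ into $W\wedge W_g$. Passing to the quotient by $\Lambda^2W_g$ we get a map
\[
\nabla\colon W_g\to (W/W_g)\otimes_L W_g,\qquad
\nabla\Big(\sum a_i\,\delta b_i\Big)=\sum[\delta a_i]\otimes\delta b_i ,
\]
where the $b_i$ are components of $jg$. It commutes with the $\partial_l$ and satisfies $\nabla(a\omega)=a\nabla\omega+[\delta a]\otimes\omega$.

\begin{Pro}\label{hull}
There is a finite-dimensional unipotent submodule $E\subset W_g$ with $W_f\cap W_g\subset E$ and $\nabla E\subset(W/W_g)\otimes E$.
\end{Pro}

\begin{proof}
Put $E_{-1}:=0$ and $E_0:=W_f\cap W_g$. The finitely generated $D$-module $\cE:=D\,\delta f\cap D\,\delta g$ spans $K\otimes E_0$, and $J(\cE)\supset J(f)+J(g)$. By Definition~\ref{nochar}(i), every minimal prime of $J(\cE)$ that meets $\hO$ trivially contains all $\xi_l$. Hence $K\otimes\operatorname{gr}\cE$, and with it $E_0$, has finite dimension. By Definition~\ref{nochar}(ii) and Lemmata \ref{smooth}--\ref{purity}, $E_0$ is trivial.

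Suppose we have finite-dimensional submodules $E_{i-1}\subset E_i$ of $W_g$ such that $E_i/E_{i-1}$ is trivial and $\nabla E_{i-1}\subset(W/W_g)\otimes E_i$. Then $\nabla$ induces an $L$-linear morphism of modules
\[
E_i/E_{i-1}\longrightarrow (W/W_g)\otimes(W_g/E_i).
\]
Let $A\subset W/W_g$ and $A'\subset W_g/E_i$ be the smallest subspaces such that the image lies in $A\otimes A'$. Each is spanned by the contractions of the image with the linear forms on the other factor. They are therefore finite-dimensional, and by the Leibniz rule they are submodules. Contraction gives a surjective morphism
\begin{equation}\label{contr}
(E_i/E_{i-1})\otimes A^*\longrightarrow A'.
\end{equation}

Let $\varrho$ be irreducible. If $\varrho$ is not characteristic for $g$, then $A'$ is smooth at $(\varrho)$ by Lemma~\ref{smooth}. Otherwise $\varrho$ is not characteristic for $f$. Since $W/W_g$ is a quotient of $W_f$, the module $A$ is then smooth at $(\varrho)$, and so is $A'$ by \eqref{contr}. Thus $A'$ is trivial by Lemma~\ref{purity}. Its preimage $E_{i+1}\subset W_g$ satisfies $\nabla E_i\subset(W/W_g)\otimes E_{i+1}$, so the construction can be continued.

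The module $K\otimes W_g$ is finitely generated over the Noetherian ring of differential operators with coefficients in $K$. Hence the sequence $(E_i)$ stabilizes, and its union is the required $E$.
\end{proof}

\section{Convergence of formal leaves}\label{leaves}

\subsection{Ordinary differential equations}
The following is a form of a classical convergence criterion (cf.\ \cite{Ma89}).

\begin{Lem}\label{ode}
Let $r$ be one variable, $c=(c_1,\dots,c_\rho)$, and let $\hat c\in(r\C\dbl r\dbr)^\rho$ solve $c'=F(r,c)$, where $F$ has components in $\C\{r,c\}[1/r]$. Suppose that
\[
\Lambda:=rS^{-1}\big(F_c(r,\hat c)\,S-S'\big)
\]
has no pole for some invertible matrix $S$ of formal Laurent series. Then $\hat c$ converges.
\end{Lem}

\begin{proof}
Truncating $S$ at a high order, we may assume that its entries are Laurent polynomials. Let $c_0$ be the Taylor polynomial of $\hat c$ of degree $\nu$ and substitute $c=c_0+r^\mu S\eta$. The equation becomes
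\[
r\eta'+\mu\eta=r^{1-\mu}S^{-1}\big(F(r,c_0)-c_0'\big)+rS^{-1}\big(F_c(r,c_0)S-S'\big)\eta+O(r^{\mu-\kappa}),
\]
with $\kappa$ independent of $\mu$ and $\nu$. Take $\mu>\|\Lambda(0)\|$ large, where the norm is the operator norm for the maximum norm, and then $\nu$ much larger. We obtain
\[
r\eta'+(\mu-\Lambda(0))\eta=rR(r,\eta)
\]
with $R$ holomorphic at $0$, and $\hat c$ corresponds to a formal solution $\hat\eta$ with $\hat\eta(0)=0$.

The matrices $(i+\mu-\Lambda(0))^{-1}$, $i\ge1$, have norm at most $1$. Hence the components of $\hat\eta$ are majorized by the solution of $y=rR^+(r,y,\dots,y)$, where $R^+$ is a convergent common majorant of the components of $R$. That solution converges by the implicit function theorem.
\end{proof}

\subsection{Unipotent Pfaffian systems}
An analytic derivation $\theta$ of $L$ acts on $L\otimes_\C\C\dbl x,v\dbr$ by
\[
\theta(a\otimes P):=\theta a\otimes P+\sum_l a\,\theta(x_l)\otimes P_{x_l}+\sum_i a\,\theta(f_i)\otimes P_{v_i}.
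\]
Put $\ev(a\otimes P):=a\,P(x,f)\in K$, and identify $P$ with $1\otimes P$. Given $T\subset W$, we say that $P\in\C\dbl x,v\dbr$ \emph{vanishes on the leaf of $T$} if $\ev(\theta_1\cdots\theta_iP)=0$ for all $i\ge0$ and all analytic derivations $\theta_1,\dots,\theta_i$ of $L$ that annihilate $T$.

\begin{Pro}\label{leaf}
Let $T\subset W$ be a finite-dimensional unipotent submodule with $dT\subset\Omega\wedge T$. Let $z$ consist of $e$ components of $f$ such that $dx,dz$ are independent modulo $T$, and let $0\ne\Delta\in\hO$. Then there exist $\lambda\in\C^n$ with $\Delta(r\lambda)\not\equiv0$ and a holomorphic germ $\varphi\colon(\C_r\times\C^d_\sigma,0)\to(\C^n\times\C^m,0)$, for some $d$, such that:
\begin{enumerate}
\item[(i)] $\varphi$ has generic rank at least $n+e$;
\item[(ii)] $\varphi(r,\hat\sigma(r))=(r\lambda,f(r\lambda))$ for some formal $\hat\sigma$ with $\hat\sigma(0)=0$;
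\item[(iii)] $P\circ\varphi=0$ for every $P$ that vanishes on the leaf of $T$.
\end{enumerate}
\end{Pro}

\begin{proof}
\emph{Step 1: coordinates.}
In the notation of \S\ref{omega}, choose $B'$ with finitely many variables $Y$ such that $T$ has a basis in $\Omega(L')$. Split $Y=(s,p,q)$, $s=(s_0,\dots,s_d)$, so that $ds,dp$ is a basis of $\Omega(L')$ and $ds$ is a basis modulo $T$. We can require that $s$ include $x$ and $z$, and that $s_0=x_1$. Then $T$ has as a basis the components of a vector of forms
\[
\omega=dp-\sum_{j=0}^dA_j\,ds_j ,
\]
where the $A_j$ have entries in $L'$. Moreover, there is a tuple $Q$ of elements of $\fk'$, as many as there are variables $q$, with $\det Q_q\notin\fk'$. The $dQ$ span the relations defining $\Omega(L')$.

Choose a multiple $b\in B'\setminus\fk'$ of $\det Q_q$ such that the $bA_j$ have entries in $B'/\fk'$, and put $R:=(B'/\fk')[1/b]$. For each variable $t$ among $(s,p)$, the derivation $\partial_t-(Q_q^{-1}Q_t)\cdot\partial_q$ of $B'[1/b]$ annihilates $Q$ and therefore preserves $\fk'[1/b]$. It induces a derivation $\partial/\partial t$ of $R$. Set
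\[
X_j:=\frac{\partial}{\partial s_j}+A_j\cdot\frac{\partial}{\partial p},\qquad 0\le j\le d.
\]
The $X_j$ extend to analytic derivations of $L$ that annihilate $T$. The condition $dT\subset\Omega\wedge T$ says that they commute on $R$ and that $d\omega=\sum_jds_j\wedge(\partial A_j/\partial p)\,\omega$.

Since $T$ is unipotent, there is an invertible matrix $U$ over $K$ such that $\partial_l(U\omega)=C_l\,U\omega$ with strictly upper triangular matrices $C_l$. Choose $\lambda$ with $\lambda_1=1$ such that $\Delta$, $b$, $\det U$ and the denominators of $U$ and of the $C_l$ do not vanish identically on the line $x=r\lambda$. Let $\gamma(r)$ be the formal arc obtained by evaluating $Y$ on $(x,jf,jg)$ and restricting to this line. Put
\[
H(r):=\sum_j s_j'(r)\,\frac{\partial A_j}{\partial p}(\gamma(r)),\qquad C(r):=\sum_l\lambda_lC_l(r\lambda).
\]
Contracting $\omega$ and $d\omega$ with $\sum_l\lambda_l\partial_l$, we find that, along $\gamma$,
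\begin{equation}\label{arc}
p'=\sum_jA_js_j',\qquad U'+UH=CU .
\end{equation}

\emph{Step 2: blowing up along $\gamma$.}
Fix an integer $\nu$ greater than the order of $b(\gamma(r))$, let $\gamma_0$ be the Taylor polynomial of $\gamma$ of degree $3\nu$, and substitute
\begin{equation}\label{horn}
Y=\gamma_0(r)+(0,\ r^{3\nu}\sigma,\ r^{2\nu}\tilde p,\ r^{\nu}\tilde q),\qquad\sigma=(\sigma_1,\dots,\sigma_d).
\end{equation}
The arc $\gamma$ corresponds to formal series $\sigma=\hat\sigma(r)$, $\tilde p(r)$, $\tilde q(r)$ vanishing at $0$. Since $Y\equiv\gamma(r)$ modulo $r^\nu$, the function $b$ becomes a unit times a power of $r$ with exponent less than $\nu$. Furthermore,
\[
r^{-\nu}Q_q(\gamma_0)^{-1}Q(Y)=\tilde q+O(r).
\]
By the implicit function theorem, the equation $Q=0$ determines $\tilde q$ as a holomorphic function of $(r,\sigma,\tilde p)$, whose graph contains the arc.

We thus obtain a homomorphism $B'[1/b]\to\C\{r,\sigma,\tilde p\}[1/r]$. It carries the derivations of Step~1 to the coordinate vector fields of $(s,p)$. As they preserve $\fk'[1/b]$, the image of an element of $\fk'$ vanishes on the arc together with all its derivatives in $(\sigma,\tilde p)$, and is therefore zero. So the homomorphism factors through $R$. We may now regard the $X_j$ as commuting vector fields in $(r,\sigma,\tilde p)$, with poles only on $r=0$.

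\emph{Step 3: reduction to an ordinary differential equation.}
For $j\ge1$, the commuting fields
\[
r^{3\nu}X_j=\frac{\partial}{\partial\sigma_j}+r^\nu A_j\cdot\frac{\partial}{\partial\tilde p}
\]
are holomorphic. By the Frobenius theorem they have holomorphic first integrals $c(r,\sigma,\tilde p)$ with $c=\tilde p$ on $\sigma=0$. In the coordinates $(r,\sigma,c)$ we have $X_j=r^{-3\nu}\partial/\partial\sigma_j$ for $j\geq 1$. Since $X_0$ commutes with these fields, $X_0c=F(r,c)$ with $F$ as in Lemma~\ref{ode}.

By \eqref{arc}, differentiation along $\gamma$ is given by $\sum_js_j'X_j$. Hence the restriction $\hat c(r)$ of $c$ to $\gamma$ solves $c'=F(r,c)$. Let $G(r)$ be the restriction to $\gamma$ of the invertible matrix $\partial c/\partial p$. Differentiating the identities $X_0c=F$ and $X_jc=0$, $j\ge1$, with respect to $p$ gives
\[
G'+GH=F_c(r,\hat c)\,G .
\]
Together with \eqref{arc}, this shows that $S:=GU^{-1}$ satisfies $S^{-1}(F_cS-S')=C$. The matrix $C$ is strictly upper triangular. After multiplying $S$ on the right by $\operatorname{diag}(1,r^\kappa,r^{2\kappa},\dots)$ with $\kappa$ large, the matrix $S^{-1}(F_cS-S')$ has at most a simple pole. By Lemma~\ref{ode}, $\hat c$ converges.

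\emph{Step 4: the map $\varphi$.}
The complex manifold $\Sigma:=\{c=\hat c(r)\}$ has coordinates $(r,\sigma)$ and contains the arc. Let $\varphi$ be the restriction to $\Sigma$ of the components $(x,v)$ of $Y$. Then (ii) holds, and (i) follows from \eqref{horn} because $x$ and $z$ are among the variables $s$.

The homomorphism
\[
R\otimes\C\dbl x,v\dbr\to\C\dbl r,\sigma\dbr[1/r],\qquad a\otimes P\mapsto(a|_\Sigma)\,(P\circ\varphi),
\]
carries $X_j$ to $r^{-3\nu}\partial/\partial\sigma_j$ for $j\ge1$. Followed by the substitution $\sigma=\hat\sigma(r)$, it equals $\ev$ followed by restriction to the line $x=r\lambda$. Hence, if $P$ vanishes on the leaf of $T$, all $\sigma$-derivatives of $P\circ\varphi$ vanish for $\sigma=\hat\sigma(r)$. This proves (iii).
\end{proof}

\section{Main technical result}\label{main}

Theorem~\ref{indep} is the case $h=\Phi$ of the following statement.

\begin{Thm}\label{tech}
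Let $h\in\C\{x,v,w\}[w^\alpha:\alpha\ne0]$ satisfy $h(x,f,jg)=0$. Then
\[
P_h(x,v):=h(x,v,jg(x))\in I(f)\,\C\dbl x,v\dbr .
\]
\end{Thm}

\begin{proof}
\emph{Step 1: a contact system.}
Take $B':=\C\{x,v,w\}[w^\alpha:\alpha\neq0]$ in \S\ref{omega}, so that the $h$ in question are the elements of $\fk'$. Let $W_g'\subset\Omega(L')$ be spanned by the components of $\delta(jg)$. Split the components of $f$, and the variables $v$ accordingly, into $z=(z_1,\dots,z_e)$ and $u=(u_1,\dots,u_{m-e})$ in such a way that
\begin{equation}\label{split}
\Omega(L')=\Span(d\zeta)\oplus W'_g,\qquad\zeta:=(x,z).
\end{equation}
The quotient of $\Omega(L')$ by $\Span(dx)\oplus W_g'$ is spanned by $dv$ subject to the relations $h_v\,dv=0$, $h\in\fk'$, and it has the basis $dz$. Hence there are $h_1,\dots,h_{m-e}\in\fk'$ with
\[
\Delta:=\det(\partial h_i/\partial u_j)(x,f,jg)\neq0 .
\]

Let $\Xi_1,\dots,\Xi_{n+e}$ be the analytic derivations of $L'$ that annihilate $W_g'$ and satisfy $\Xi_i\zeta_j=\delta_{ij}$. On the components of $jg$, the derivation $\Xi_i$ acts as $\partial_i$ for $i\le n$ and as zero for $i>n$. So the brackets $[\Xi_i,\Xi_j]$ annihilate $\zeta$ and $jg$, and they vanish by \eqref{split}. For $\beta\in\N^{n+e}$ define the vectors
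\[
u^{(\beta)}:=\Xi^\beta u,\qquad\omega_\beta:=du^{(\beta)}-\sum_iu^{(\beta+\epsilon_i)}\,d\zeta_i ,
\]
where the $\epsilon_i$ are the unit multiindices. Let $T\subset\Omega$ be the $L$-span of the components of all $\omega_\beta$. These components are annihilated by the $\Xi_i$, so $T\subset W_g$ by \eqref{split}. Direct computation gives
\begin{equation}\label{contact}
d\omega_\beta=\sum_id\zeta_i\wedge\omega_{\beta+\epsilon_i},
\end{equation}
and consequently
\begin{equation}\label{rec}
\nabla\omega_\beta=\sum_{a=1}^e[\delta z_a]\otimes\omega_{\beta+\epsilon_{n+a}},\qquad
\partial_l\omega_\beta=\omega_{\beta+\epsilon_l}+\sum_{a=1}^e(\partial_lz_a)\,\omega_{\beta+\epsilon_{n+a}} .
\end{equation}
Thus $T$ is a submodule and $dT\subset\Omega\wedge T$.

\emph{Step 2: $T$ is finite-dimensional and unipotent.}
Let $E$ be given by Proposition~\ref{hull}. Since $\omega_0$ has components in $W$, we have $\omega_0=\delta u-\sum_au^{(\epsilon_{n+a})}\delta z_a$. So its components lie in $W_f\cap W_g\subset E$.

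Suppose that $\omega_\beta$ has components in $E$. The classes $[\delta z_a]\in W/W_g$ are independent by \eqref{split} and \S\ref{omega}. The first formula in \eqref{rec} therefore shows that every $\omega_{\beta+\epsilon_{n+a}}$ has components in $E$, and the second gives the same for every $\omega_{\beta+\epsilon_l}$, $l\le n$. By induction $T\subset E$, which proves the claim.

\emph{Step 3: every $P_h$, $h\in\fk'$, vanishes on the leaf of $T$.}
Let the $\Xi_i$ act on $L'\otimes\C\dbl x,v\dbr$ by the formula of \S\ref{leaves}. In view of their action on $jg$, the chain rule gives
\[
\ev(\Xi_{i_1}\cdots\Xi_{i_\mu}P_h)=\Xi_{i_1}\cdots\Xi_{i_\mu}\big(h(x,f,jg)\big)=0 .
\]
The elements $\Xi_{i_1}\cdots\Xi_{i_\mu}P_h$ belong to $\C[u^{(\beta)}:\beta\in\N^{n+e}]\otimes\C\dbl x,v\dbr$. An analytic derivation $\theta$ that annihilates $T$ agrees with $\sum_i\theta(\zeta_i)\Xi_i$ on $\zeta$ and on all $u^{(\beta)}$, hence on this ring. So the $L$-span of these elements is stable under every such $\theta$. It contains $P_h$ and is annihilated by $\ev$, as required.

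\emph{Step 4: conclusion.}
Apply Proposition~\ref{leaf} to $T$, $z$ and $\Delta$. Let $\fq_0\subset\C\{x,v\}$ and $\fq\subset\C\dbl x,v\dbr$ be the prime ideals attached to $\varphi$ in Theorem~\ref{rank}. By Step~3, $P_h\in\fq$ for all $h\in\fk'$.

Let $\mathfrak a\subset\C\dbl x,v\dbr$ be the prime ideal of the arc $(r\lambda,f(r\lambda))$. It contains both $\fq$ and the ideal $(v-f(x))$ of the graph of $f$. Since $\Delta(r\lambda)\not\equiv0$, the series $P_{h_1},\dots,P_{h_{m-e}}$ are part of a regular system of parameters of the regular local ring $\C\dbl x,v\dbr_{\mathfrak a}$. Hence exactly one minimal prime $\fq_1$ over them lies in $\mathfrak a$, and it has height $m-e$. It follows that $\fq_1\subset\fq$ and $\fq_1\subset(v-f(x))$. If $\rho$ is the generic rank of $\varphi$, then
\[
n+e\le\rho\le\dim\C\dbl x,v\dbr/\fq\le\dim\C\dbl x,v\dbr/\fq_1=n+e .
\]
Thus $\fq=\fq_1$, and Theorem~\ref{rank} gives $\fq=\fq_0\C\dbl x,v\dbr$. Finally, $\fq_0\subset\fq_1\subset(v-f(x))$ means that $\fq_0\subset I(f)$. Therefore $P_h\in I(f)\,\C\dbl x,v\dbr$ for all $h\in\fk'$.
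\end{proof}

\section{Proofs of Theorem \ref{approx} and Corollaries \ref{scalar} and \ref{CR}}\label{proofs}

\begin{Lem}\label{flat}
Let $\pi$ be flat, and let $f,\tilde f$ be formal maps on its target. If $I(\tilde f)\supset I(f)$, then $I(\tilde f\circ\pi)\supset I(f\circ\pi)$.
\end{Lem}

\begin{proof}
Choose linear functions $t(x)$ such that $(\pi,t)\colon(\C^n,0)\to(\C^n_{y,t},0)$ is finite. Then $\C\{x,v\}$ is a free module over $\C\{y,t,v\}$ with a finite basis $e_i(x)$, which remains a basis after completion. Expanding in $t$, write
\[
h(x,v)=\sum_{i,\alpha}e_i(x)\,t(x)^\alpha\, h_{i\alpha}(\pi(x),v).
\]
Then $h\in I(f\circ\pi)$ if and only if all $h_{i\alpha}$ belong to $I(f)$, and likewise for $\tilde f$.
\end{proof}

\begin{Lem}\label{web}
Under the assumptions of Theorem~{\rm\ref{approx}}, with $k\ge2$, the maps $f:=f_1\circ\pi_1$ and $g:=(f_2\circ\pi_2,\dots,f_k\circ\pi_k)$ have no common characteristics.
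\end{Lem}

\begin{proof}
The components of $f_i\circ\pi_i$ are annihilated by $\fX(\pi_i)$. Hence $J(f)$ contains the symbols of all fields in $\fX(\pi_1)$, and $J(g)$ contains the product of the symbols of any $X_2\in\fX(\pi_2),\dots,X_k\in\fX(\pi_k)$. Let $\mathfrak g_j$ be the Lie algebra generated by $\fX(\pi_1)$ and $\fX(\pi_j)$, and let $\mathfrak d_j\subset\hO$ be the ideal generated by the determinants of $n$-tuples of fields in $\mathfrak g_j$. By assumption, and since completion preserves heights, $\mathfrak d_j$ lies in no prime of height at most one.

A prime $\fP\supset J(f)+J(g)$ contains the symbols of $\fX(\pi_1)$ and of $\fX(\pi_j)$ for some $j\ge2$. If it is involutive, it contains those of $\mathfrak g_j$, and hence $\mathfrak d_j\xi_l$ for all $l$ by Cramer's rule. This gives condition (i) of Definition~\ref{nochar}.

Similarly, if $\varrho$ is characteristic for $f$ and $g$, then for some $j\geq 2$ we have $X\varrho\in(\varrho)$ for all $X\in\mathfrak g_j$. Thus $\mathfrak d_j\,\partial_l\varrho\subset(\varrho)$ for all $l$. Some $\partial_l\varrho$ has smaller order than $\varrho$, so $\mathfrak d_j\subset(\varrho)$, a contradiction.
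\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{approx}}]
By Lemma~\ref{web} and Theorem~\ref{indep}, the components of $\Phi(x,v,f_2\circ\pi_2,\dots,f_k\circ\pi_k)$ lie in $I(f_1\circ\pi_1)\,\C\dbl x,v\dbr$. (For $k=1$ this is obvious.) By Lemma~\ref{flat} they vanish for $v=g_1\circ\pi_1$, so $(g_1,f_2,\dots,f_k)$ solves \eqref{eq}. We apply the same argument to the second entry of this new solution, and so on. Hence $(g_1,\dots,g_k)$ is a solution. By \cite{A68}, applied to generators of $I(f_i)$, each $g_i$ can be chosen convergent and equal to $f_i$ up to any given order.
\end{proof}

\begin{proof}[Proof of Corollary {\rm\ref{scalar}}]
A divergent scalar series $f$ has $I(f)=0$. Indeed, a nonzero $h\in I(f)$ would have infinitely many roots by \cite{A68}, and hence infinitely many distinct prime factors. So in the first assertion Theorem~\ref{indep} gives $\Phi(x,v,g(x))=0$, and the coefficients of $\Phi$ as a series in $v$ lie in $I(g)=0$. In the second assertion we may take for each $g_i$ an arbitrary multiple of the first coordinate, which gives $\Phi=0$.

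Finally, let $\pi,\pi'$ be coprime nonconstant functions vanishing at $0$. The map $(\pi,\pi')$ is open, so $\fX(\pi)$ and $\fX(\pi')$ together span $T\C^n$ at generic points. The analytic set where their Lie algebra does not span is invariant under the flows of these fields. A hypersurface component of it would be tangent to all fields $\pi_{x_i}\partial_j-\pi_{x_j}\partial_i$, so $\pi$ would be constant, hence zero, on it. The same would hold for $\pi'$, contrary to coprimality.
\end{proof}

\begin{proof}[Proof of Corollary {\rm\ref{CR}}]
Let the components of $\rho'$ generate the ideal of $M'$ at $f(0)$. The map $f$ sends $M$ into $M'$ if and only if $\rho'(f(Z),\bar f(\zeta))=0$ on $\mathcal M$. This is an equation of the form \eqref{eq} in the $2k$ unknowns $f_j,\bar f_j$. Choose convergent $g_j$ with $I(g_j)\supset I(f_j)$ that agree with $f_j$ to the given order. Then $I(\bar g_j)\supset I(\bar f_j)$, and Theorem~\ref{approx} gives $\rho'(g(Z),\bar g(\zeta))=0$ on $\mathcal M$.
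\end{proof}

\section{Examples and proof of Theorem \ref{coord}}\label{last}

The first example is a variant of the one in \cite{Ga71}. The second rests on an irregular singular differential equation, as do the divergent CR-equivalences of \cite{KS16}.

\begin{Exa}\label{pade}
For $d\ge1$ choose polynomials $p_d,q_d$ of degree at most $d$ with $p_d(y)+e^yq_d(y)=O(y^{2d+1})$, normalized so that the largest modulus of their coefficients is $1$. The Taylor coefficients of $p_d+e^yq_d$ are bounded by $(d+1)/(d+1)!=1/d!$. Hence
\[
b(x,y):=\sum_{d\geq 1} d!\,x^d\big(p_d(y)+e^yq_d(y)\big)
\]
converges. Since $e^y$ is not rational, the equation
\[
f_1(x,xy)+e^yf_2(x,xy)=b(x,y)
\]
has exactly one formal solution. Its homogeneous part of degree $d$ has a coefficient of modulus $d!$, so it diverges. Thus the single nonflat map $(x,y)\mapsto(x,xy)$ lacks the approximation property.
\end{Exa}

\begin{Exa}\label{euler}
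The submersions $\pi_1=x$ and $\pi_2=x/(1+xy)$ on $(\C^2,0)$ have transversal fibers off the line $x=0$. Let $\mathsf E(x)=\sum_{j\ge0}(-1)^jj!\,x^{j+1}$ be the unique formal solution of $x^2\mathsf E'+\mathsf E=x$. The series $H:=\mathsf E\circ\pi_2-e^y\,\mathsf E\circ\pi_1$ satisfies $H_y=H-\pi_2$ and $H(x,0)=0$, so it converges. If $f_2\circ\pi_2-e^yf_1\circ\pi_1=H$, then the terms of order $0$ and $1$ in $y$ give $f_1=f_2=\mathsf E$. So this equation has a formal solution and no convergent one.
\end{Exa}

We need one more known result. For a single variable $t$ and a tuple $y$, let $\mathcal A(y)\subset\C\dbl t,y\dbr$ be the ring of all series $H(y,u(t))$, where $H$ is convergent and $u$ is a finite tuple of elements of $t\C\dbl t\dbr$. These rings form a Weierstrass system over $\C\dbl t\dbr$. Consequently, if a finite system of equations in $\mathcal A(y,v)$ has a formal solution $v(t,y)$ vanishing at $0$, then it has solutions with components in $\mathcal A(y)$ that agree with $v(t,y)$ to any order \cite[Theorem~1.1 and \S5]{DL80}; see also \cite[\S5]{R18}.

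\begin{proof}[Proof of Theorem {\rm\ref{coord}}]
\emph{Necessity.} Suppose that $J_1$ contains two indices, say $1$ and $2$, each of which lies in some other set.

Assume first that both lie in one other set $J_2$. After exchanging $J_1$ and $J_2$ if necessary, there is an index, say $3$, in $J_1\setminus J_2$. With $b$ from Example~\ref{pade}, consider
\[
f_1+e^{x_3}f_2+(x_2-x_1x_3)\,h=b(x_1,x_3),
\]
where $f_1,f_2$ depend on the variables in $J_2$ and $h$ on those in $J_1$. The example provides a formal solution. A convergent one would contradict the example after setting $x_2=x_1x_3$ and $x_j=0$ for $j>3$.

Otherwise we may assume $1\in J_2\setminus J_3$ and $2\in J_3\setminus J_2$. In the spirit of \cite{B77}, consider
\[
f_3-f_1-(x_2-x_1)f_2=(x_2-x_1)^2h,\qquad x_1^2f_2+f_1=x_1,
\]
where $f_1,f_2$ depend on the variables in $J_2$, $f_3$ on those in $J_3$, and $h$ on those in $J_1$. There is a formal solution with $f_1=\mathsf E(x_1)$, $f_2=\mathsf E'(x_1)$ and $f_3=\mathsf E(x_2)$. Conversely, for any solution, setting $x_j=0$ for $j>2$ gives $f_2=f_1'$ and then $f_1=\mathsf E$. So no solution converges.

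\emph{Sufficiency.} Under the stated condition the sets $J_i$ fall into classes involving disjoint groups of variables. Each class is either a single set or consists of sets of variables $(t,y_i)$ with one common variable $t$ and pairwise disjoint tuples $y_i$.

We replace the unknowns by convergent ones, one class at a time. Substitute the current unknowns of the other classes into $\Phi$ and expand in the variables foreign to the given class. The coefficients are convergent equations for the unknowns of this class, and finitely many of them suffice. We may therefore assume that there is one class and that it involves all variables. If it is a single set, \cite{A68} applies.

Otherwise fix $i$, substitute the unknowns $f_j$, $j\ne i$, and expand in the $y_j$, $j\neq i$. The resulting equations for $f_i$ belong to $\mathcal A(y_i,v_i)$, and finitely many suffice because $\C\dbl t,y_i,v_i\dbr$ is Noetherian. By the result quoted above, we can replace $f_i$ by a solution with components in $\mathcal A(y_i)$ without changing a given jet. After doing so for each $i$ in turn, we have $f_i=H_i(y_i,u(t))$ with convergent $H_i$ and one formal tuple $u(t)$. Expanding $\Phi=0$ in all the $y_i$ now gives convergent equations for $u(t)$ alone. By \cite{A68}, $u$ can be replaced by a convergent solution with the same jet of any given order. This yields the required convergent $f_i$.
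\end{proof}

\end{document}
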